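\documentclass[english]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Observability of the Schr\"odinger equation in a ball reduces to observability of single spherical harmonics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Schr\"odinger equation can sometimes be observed from regions that many rays never reach. Anantharaman, L\'eautaud and Maci\`a proved that, in the disk, any boundary arc is such a region. Their proof is two-dimensional and gives no bound on the constant. We treat the ball of any dimension. Observability holds in every time $T$ from any open part of the boundary that meets all great circles, and it fails if the closure of that part misses a great circle. The constant is at most $e^{C/T}$ for small $T$. This rate is optimal, and it is new also for the disk. The proof separates the degrees of the spherical harmonics using only local data, by showing that a two-dimensional nonharmonic Fourier system built from Bessel zeros is a Riesz sequence on arbitrarily small rectangles. The method also gives the bound $e^{C/T}$ for interior observation in the ball, and for every nonempty open subset of a flat torus.
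\end{abstract}

\noindent\textbf{Keywords:} Schr\"odinger equation, observability, cost of fast controls, Riesz sequences, nonharmonic Fourier series, Bessel zeros, spherical harmonics.

\section{Introduction}

\subsection{Observing the Schr\"odinger equation}

An evolution equation is \emph{observable} from a region if the measurements made there during a time $T$ determine the initial state with Lipschitz stability. By duality, this is the same as exact controllability from that region, and the stability constant measures the cost of the control.

For the wave equation, observability is governed by the \emph{geometric control condition} (GCC): every ray has to reach the region \cite{BLR}. For the Schr\"odinger equation the GCC is sufficient, in every time $T>0$ \cite{Lebeau}, but it is not always necessary. The regions that do suffice depend on the global dynamics of the rays, and they have been identified in few geometries. This paper deals with the Euclidean ball.

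\subsection{Mathematical models}

Let $\Omega$ be the open unit ball of $\R^d$, $d\ge2$, and let $\Sph=\partial\Omega$. We consider
\begin{equation}\label{eq:S}
\begin{cases}
i\partial_tu+\Delta u=0 & \text{in }\Omega\times\R,\\
u=0 & \text{on }\Sph\times\R,\\
u(\cdot,0)=f & \text{in }\Omega.
\end{cases}
\end{equation}

\subsubsection{Boundary observation}
The normal derivative $\partial_ru$ is recorded on an open set $\Gamma\subseteq\Sph$. One asks for a constant $K$ such that
\begin{equation}\label{eq:bdry}
\|\nabla f\|_{L^2(\Omega)}^2\le K\int_0^T\|\partial_ru(\cdot,t)\|_{L^2(\Gamma)}^2\,dt,\qquad f\in H^1_0(\Omega).
\end{equation}

\subsubsection{Interior observation}
The solution itself is recorded on a relatively open set $\omega\subseteq\overline\Omega$. The corresponding inequality is
\begin{equation}\label{eq:int}
\|f\|_{L^2(\Omega)}^2\le K\int_0^T\|u(\cdot,t)\|_{L^2(\omega)}^2\,dt,\qquad f\in L^2(\Omega).
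\end{equation}

\subsection{Observability without geometric control}

Two problems arise.
\begin{enumerate}
\item For which $\Gamma$ and $\omega$ do \eqref{eq:bdry} and \eqref{eq:int} hold?
\item How fast does the best constant $K$ grow as $T\to0$?
\end{enumerate}
The results that go beyond the GCC come mainly from two methods.

The first uses \emph{nonharmonic Fourier series}. Haraux \cite{Haraux}, Jaffard \cite{Jaffard} and Komornik \cite{Komornik} developed it for rectangles and tori, where any nonempty open set suffices; the theory of Kahane \cite{Kahane} is the basic tool. Tenenbaum and Tucsnak \cite{TT} made the method effective for boundary observation in a rectangle by counting lattice points near ellipses. Their constants grow faster than $e^{C/T}$.

The second method is \emph{microlocal}. It covers potentials on tori \cite{AM,BZ} and negatively curved surfaces \cite{DJN}. The closest work to ours is that of Anantharaman, L\'eautaud and Maci\`a \cite{ALM}. For $d=2$ they prove \eqref{eq:bdry} for every nonempty $\Gamma$, and \eqref{eq:int} for every $\omega$ that meets the boundary. They also allow a class of potentials. Their argument rests on two-microlocal measures for the planar billiard and proceeds by contradiction, so it does not estimate $K$.

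As for the second problem, the rate $e^{C/T}$ is known under the GCC, by work of Miller \cite{Miller}. To our knowledge, both problems are open in the ball when the GCC fails: the first for $d\ge3$, and the second for every $d\ge2$.

\subsection{Main contribution of this work}

A \emph{great circle} is the intersection of $\Sph$ with a two-dimensional linear subspace. For $d=2$ the only great circle is $\Sph$ itself.

\begin{Theorem}\label{thm:main}
Let $d\ge2$.
\begin{enumerate}
\item If $\Gamma$ meets every great circle, there is $C>0$ such that \eqref{eq:bdry} holds with $K=e^{C/T}$ for all $T\in(0,1]$. If $\omega$ meets every great circle, the same is true of \eqref{eq:int}.
\item If some great circle is disjoint from $\overline\Gamma$, then \eqref{eq:bdry} fails for all $T$ and $K$. If some great circle is disjoint from $\overline\omega$, then \eqref{eq:int} fails for all $T$ and $K$.
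\item There is $c>0$ such that, even for $\Gamma=\Sph$, inequality \eqref{eq:bdry} forces $K\ge e^{c/T}$ for all small $T$.
\end{enumerate}
\end{Theorem}

This answers the first problem up to the difference between a set and its closure. For example, $\Gamma$ may be any neighbourhood of the half-equator $\{x\in\Sph:x_d=0,\ x_1\ge0\}$. Such a set can have arbitrarily small area, and it then violates the GCC, since it misses the ray bouncing between the poles. By the usual duality \cite{Lebeau,Machtyngier}, part 1 yields exact controllability in $H^{-1}(\Omega)$ by Dirichlet controls in $L^2(\Gamma\times(0,T))$, at cost at most $e^{C/T}$.

Our starting point is an idea of Alberti, Campodonico and Santacesaria \cite{ACS} in photoacoustic tomography. They test the boundary data of a wave in the disk or in the ball against masks given by spherical harmonics. Each mask produces a nonharmonic Fourier series in time whose frequencies are the zeros of a single Bessel function. The gaps between these zeros give a Riesz bound that does not depend on the mask. (For a related use of Bessel zeros, see \cite{HKT}.)

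These masks occupy the whole sphere, whereas our data live on $\Gamma$. We obtain their effect locally by adding a variable $s$ dual to the degree of the harmonic, through a short wave propagation on $\Sph$. The series attached to the different masks then merge into one series in $(t,s)$, and we prove a Riesz bound for it on arbitrarily small rectangles. What is left is to observe one spherical harmonic at a time, and this is where great circles appear.

The tools developed for the ball also give the following quantitative form of the results of \cite{Jaffard,Komornik}, which we do not know to have been proved before.

\begin{Theorem}\label{thm:torus}
Let $\mathbb T$ be a flat torus of any dimension and let $\omega\subseteq\mathbb T$ be open and nonempty. There is $C>0$ such that
\[
\|f\|_{L^2(\mathbb T)}^2\le e^{C/T}\int_0^T\|e^{it\Delta}f\|_{L^2(\omega)}^2\,dt,\qquad f\in L^2(\mathbb T),\ T\in(0,1].
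\]
\end{Theorem}

Several other ideas are borrowed. The appearance of a lower-dimensional Schr\"odinger equation near periodic rays is central to \cite{ALM,AM,BZ}. Covering all directions by periodic ones through Dirichlet's approximation theorem is a device of Lochak \cite{Lochak}. Localising functions of the Laplacian by finite speed of propagation goes back to \cite{CGT}. The new step is to carry out the reduction of dimension with band-limited multipliers and exponentially small errors.

\subsection{Structure of the paper}

Section~\ref{sec:ball} states the Riesz bound and derives Theorem~\ref{thm:main} from it. The bound is proved in Section~\ref{sec:riesz}, and tori are treated in Section~\ref{sec:torus}. Appendix~\ref{app:debye} supplies the Bessel asymptotics that we need. Appendix~\ref{app:mult} contains the general lemmas on Riesz sequences and multipliers, and does not depend on the rest of the paper.

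\section{Observation in the ball}\label{sec:ball}

\subsection{A general inequality}

Let $V_l$ be the space of spherical harmonics of degree $l\in\N=\{0,1,\dots\}$, and put $\nu_l=l+\frac{d-2}2$. Write $j_{\nu,k}$, $k\ge1$, for the positive zeros of the Bessel function $J_\nu$. For each $l$, the functions
\[
v_{l,k}(r)=\sqrt2\,r^{1-d/2}\,\frac{J_{\nu_l}(j_{\nu_l,k}r)}{J_{\nu_l}'(j_{\nu_l,k})},\qquad k\ge1,
\]
form an orthonormal basis of $L^2((0,1),r^{d-1}dr)$, and $v_{l,k}'(1)=\sqrt2\,j_{\nu_l,k}$. The solution of \eqref{eq:S} is
\begin{equation}\label{eq:u}
u(r\theta,t)=\sum_{l,k}e^{-ij_{\nu_l,k}^2t}\,v_{l,k}(r)\,Y_{l,k}(\theta),\qquad Y_{l,k}\in V_l,
\end{equation}
where
\begin{equation}\label{eq:norms}
\|f\|_{L^2(\Omega)}^2=\sum_{l,k}\|Y_{l,k}\|_{L^2(\Sph)}^2,\qquad
\|\nabla f\|_{L^2(\Omega)}^2=\sum_{l,k}j_{\nu_l,k}^2\|Y_{l,k}\|_{L^2(\Sph)}^2 .
\end{equation}
As in \cite{ACS}, a mask $\Phi\in V_l$ selects the zeros of one Bessel function:
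\[
(\partial_ru(\cdot,t),\Phi)_{L^2(\Sph)}=\sqrt2\sum_k j_{\nu_l,k}\,(Y_{l,k},\Phi)_{L^2(\Sph)}\,e^{-ij_{\nu_l,k}^2t}.
\]
These frequencies are separated, uniformly in $l$ (Lemma~\ref{lem:zeros}). Summing the upper Riesz bounds over an orthonormal basis of masks shows that $f\mapsto\partial_ru$ is bounded from $H^1_0(\Omega)$ to $L^2(\Sph\times(0,T))$. It is therefore enough to prove \eqref{eq:bdry} and \eqref{eq:int} when the sum \eqref{eq:u} is finite.

We collect the frequencies of all masks, in all dimensions, in the planar set
\[
\Lambda=\bigl\{(j_{|n|,k}^2,\,n):\ n\in\tfrac12\Z,\ k\ge1\bigr\}.
\]

\begin{Theorem}\label{thm:riesz}
For every $\eps\in(0,1]$ there is $C>0$ such that, for all $T\in(0,1]$ and all finitely supported $(a_p)_{p\in\Lambda}$,
\[
\sum_{p\in\Lambda}|a_p|^2\le e^{C/T}\int_{-T}^T\int_{-\eps}^{\eps}\Bigl|\sum_{p=(\tau,n)\in\Lambda}a_p\,e^{i(\tau t+ns)}\Bigr|^2ds\,dt .
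\]
\end{Theorem}

The proof is given in Section~\ref{sec:riesz}. The theorem implies that distinct modes in \eqref{eq:u} cannot cancel one another on any open part of the sphere.

\begin{Proposition}\label{prop:reduction}
Let $\Gamma\subseteq\Sph$ be open and $E\subseteq\Gamma$ be compact. There is $C>0$ such that, for all $T\in(0,1]$ and all finite families $Y_{l,k}\in V_l$,
\[
\sum_{l,k}\|Y_{l,k}\|_{L^2(E)}^2\le e^{C/T}\int_0^T\Bigl\|\sum_{l,k}e^{-ij_{\nu_l,k}^2t}\,Y_{l,k}\Bigr\|_{L^2(\Gamma)}^2dt .
\]
\end{Proposition}

\begin{proof}
Choose $\eps\in(0,1]$ smaller than the geodesic distance from $E$ to $\Sph\setminus\Gamma$. The operator $P=(-\Delta_\Sph+\frac{(d-2)^2}{4})^{1/2}$ acts on $V_l$ as multiplication by $\nu_l$. The propagator $\cos(sP)$ is a contraction of $L^2(\Sph)$ and has propagation speed one. Hence, for $|s|\le\eps$,
\begin{equation}\label{eq:speed}
\|\cos(sP)h\|_{L^2(E)}=\|\cos(sP)(1_\Gamma h)\|_{L^2(E)}\le\|h\|_{L^2(\Gamma)}.
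\end{equation}
Let $g(t)$ be the sum in the statement, and set
\[
G(t,s,\theta)=\bigl(\cos(sP)g(t)\bigr)(\theta)=\sum_{l,k}e^{-ij_{\nu_l,k}^2t}\cos(\nu_ls)\,Y_{l,k}(\theta).
\]
For fixed $\theta$, the function $(t,s)\mapsto G(\frac T2-t,s,\theta)$ is an exponential sum with frequencies $(j_{\nu_l,k}^2,\pm\nu_l)\in\Lambda$. The squared moduli of its coefficients add up to at least $\frac12\sum|Y_{l,k}(\theta)|^2$. Theorem~\ref{thm:riesz}, applied with $T/2$, gives
\[
\sum_{l,k}|Y_{l,k}(\theta)|^2\le2e^{2C/T}\int_0^T\int_{-\eps}^\eps|G(t,s,\theta)|^2\,ds\,dt .
\]
Integrate over $\theta\in E$ and use \eqref{eq:speed}.
\end{proof}

\subsection{Boundary observation}

The observation of a single harmonic is classical. We recall the argument.

\begin{Lemma}\label{lem:single}
If the open set $\Gamma\subseteq\Sph$ meets every great circle, there are a compact set $E\subseteq\Gamma$ and $C>0$ such that $\|Y\|_{L^2(\Sph)}\le C\|Y\|_{L^2(E)}$ for all $l\in\N$ and $Y\in V_l$.
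\end{Lemma}

\begin{proof}
The space of great circles is compact, and meeting an open set is an open condition. So there is a compact $E\subseteq\Gamma$ whose interior meets every great circle. Suppose that a sequence of normalised harmonics tends to zero in $L^2(E)$. Their degrees tend to infinity, because each $V_l$ is a finite-dimensional space of analytic functions. A subsequence then has a semiclassical measure, which is a probability measure on the unit cotangent bundle invariant under the geodesic flow \cite[Chapter~5]{Zworski}. It vanishes over the interior of $E$, and hence everywhere by invariance. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 1, boundary case]
Take $E$ from Lemma~\ref{lem:single}. Apply Proposition~\ref{prop:reduction} to the family $\sqrt2\,j_{\nu_l,k}Y_{l,k}$, for which the sum is $\partial_ru$. Then use Lemma~\ref{lem:single} on each term, and \eqref{eq:norms}.
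\end{proof}

\subsection{Interior observation}

Every mode keeps a fixed share of its mass near the boundary.

\begin{Lemma}\label{lem:shell}
For $\eta\in(0,1)$ there is $c>0$ such that $\int_{1-\eta}^1v_{l,k}^2\,r^{d-1}dr\ge c$ for all $l,k$.
\end{Lemma}

\begin{proof}
Let $\varphi=v_{l,k}Y$ with $Y\in V_l$ real and normalised, and let $j=j_{\nu_l,k}>2$. Take a smooth vector field $X$ that equals $x$ near $\Sph$ and vanishes for $|x|\le1-\eta/2$. Rellich's identity, followed by Caccioppoli's inequality, gives
\[
2j^2=\int_\Sph|\partial_r\varphi|^2
=\int_\Omega\Bigl(2\,DX\nabla\varphi\cdot\nabla\varphi-(\operatorname{div}X)\bigl(|\nabla\varphi|^2-j^2\varphi^2\bigr)\Bigr)
\le C_\eta\, j^2\int_{1-\eta<|x|<1}\varphi^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 1, interior case]
Let $E$ be given by Lemma~\ref{lem:single} for the set $\omega\cap\Sph$. By compactness there are an open set $\Gamma\supseteq E$ and $\eta\in(0,1)$ such that $r\theta\in\omega$ for $1-\eta<r<1$ and $\theta\in\Gamma$. For each such $r$, apply Proposition~\ref{prop:reduction} to the family $v_{l,k}(r)Y_{l,k}$. Integrate against $r^{d-1}dr$, and use Lemmas~\ref{lem:single} and~\ref{lem:shell} together with \eqref{eq:norms}.
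\end{proof}

\subsection{Optimality}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 2]
After a rotation, the great circle lies in the $(x_1,x_2)$-plane. Then $x_1^2+x_2^2\le\kappa^2$ on the observation set, for some $\kappa\in(0,1)$. Let $Y_l$ be the harmonic $(x_1+ix_2)^l$, normalised in $L^2(\Sph)$, and take the eigenfunction $f_l=v_{l,1}Y_l$ as initial state.

The normalising factor grows at most polynomially in $l$, so $\|Y_l\|_{L^2(\Gamma)}\to0$. This rules out \eqref{eq:bdry}. Next, keeping only the angular derivative in the $(x_1,x_2)$-plane, we find
\[
j_{\nu_l,1}^2=\|\nabla f_l\|_{L^2(\Omega)}^2\ge l^2\int_\Omega\frac{|f_l|^2}{x_1^2+x_2^2}\ge l^2\Bigl(1+(\kappa^{-2}-1)\|f_l\|_{L^2(\omega)}^2\Bigr).
\]
Since $j_{\nu,1}/\nu\to1$ as $\nu\to\infty$ \cite[Chapter~XV]{Watson}, we get $\|f_l\|_{L^2(\omega)}\to0$. This rules out \eqref{eq:int}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 3]
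Put $\tau_k=j_{\nu_0,k}^2$, so that $\tau_k\le C_dk^2$. For $N\ge1$ choose a unit vector $a\in\CC^{N+1}$ with $\sum_ka_k\tau_k^m=0$ for $0\le m<N$. Let $f=\sum_ka_k\tau_k^{-1/2}v_{0,k}Y_0$, where $Y_0$ is a normalised constant. Then $\|\nabla f\|_{L^2(\Omega)}=1$. By Taylor's formula, for $0\le t\le T$,
\[
\|\partial_ru(\cdot,t)\|_{L^2(\Sph)}=\sqrt2\,\Bigl|\sum_ka_ke^{-i\tau_kt}\Bigr|
\le\sqrt{2N+2}\,\frac{(4C_dN^2T)^N}{N!}\le\sqrt{2N+2}\,(4eC_dNT)^N .
\]
Take $N=\lfloor(4e^2C_dT)^{-1}\rfloor$.
\end{proof}

\section{The Riesz bound for Bessel frequencies}\label{sec:riesz}

\subsection{Three frequency ranges}

We use the classes $\M(T,\eps)$ of band-limited multipliers and the window $\rho$ of Definition~\ref{def:M}, with $D=1$. Fix $\eps\in(0,1]$ and let $T\in(0,1]$. Constants may depend on $\eps$, but never on $T$ or on the point of $\Lambda$ under consideration. We write $p=(x^2,n)$ and $p'=(x'^2,n')$, with $x,x'>0$, for points of $\Lambda$. The points with a given $n$ form a \emph{column}.

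\begin{Lemma}\label{lem:zeros}
Let $\nu,\nu'\in\frac12\N$.
\begin{enumerate}
\item We have $j_{\nu,1}>\max(\nu,2)$ and $j_{\nu,k+1}-j_{\nu,k}>3$.
\item If $0<\nu<\nu'$, then $j_{\nu',k}^2-j_{\nu,k}^2\ge\nu'^2-\nu^2$ and $j_{\nu',k}\le\frac{\nu'}{\nu}j_{\nu,k}$.
\item If $X>\nu\ge\frac12$, distinct zeros of $J_\nu$ in $(0,X]$ are at least $\pi\bigl(1-(\nu^2-\frac14)/X^2\bigr)^{-1/2}$ apart.
\end{enumerate}
\end{Lemma}

\begin{proof}
The bound on $j_{\nu,1}$ is classical \cite[Chapter~XV]{Watson}. The gap is the one used in \cite[Section~3.1]{ACS}: by \cite{EL} it is at least $\pi$ for $\nu\ge\frac12$, and at least $j_{0,2}-j_{0,1}>3.1$ for $\nu=0$. Part 2 is the min--max principle for the forms $\int_0^1(|w'|^2+\nu^2r^{-2}|w|^2)\,r\,dr$ in $L^2(r\,dr)$, with $w(1)=0$. Their eigenvalues are the $j_{\nu,k}^2$, and their domain is the same for all $\nu>0$. Part 3 is Sturm's comparison theorem for $\sqrt x\,J_\nu(x)$.
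\end{proof}

By part 1, the set $\Lambda$ is $\frac12$-separated. So \eqref{eq:M} holds with $M=C/T$. We fix $A>0$ such that
\begin{equation}\label{eq:A}
Me^{-A/T}\le\tfrac14\qquad\text{for all }T\in(0,1].
\end{equation}
We say that $F_p\in\M(T,\eps)$ \emph{isolates} $p$ if
\[
F_p(p)=1,\qquad\|F_p\|_\infty\le e^{C/T},\qquad|F_p|\le e^{-A/T}\ \text{ on }\Lambda\setminus\{p\}.
\]
Given $\delta\in(0,\frac14]$ and $C_0\ge1$, we call $p$
\begin{itemize}
\item \emph{glancing} if $x>C_0/T$ and $|n|\ge(1-\delta)x$;
\item \emph{transversal} if $x>C_0/T$ and $|n|<(1-\delta)x$;
\item \emph{low} if $x\le C_0/T$.
\end{itemize}
The names refer to the angle $\arccos(n/x)$ at which the corresponding rays hit the boundary.

\begin{Proposition}\label{prop:ranges}
The following statements hold, uniformly in $T\in(0,1]$.
\begin{enumerate}
\item There is $\delta$ such that, for all large $C_0$, the matrix $\rho(p'-p)$, indexed by glancing $p$ and by $p'\in\Lambda\setminus\{p\}$, has row sums and column sums at most $\frac14$.
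\item For every $\delta$ and all large $C_0$, each transversal point can be isolated.
\item For every $C_0$, each low point can be isolated, with $C$ depending on $C_0$.
\end{enumerate}
\end{Proposition}

We first check that this is enough.

\begin{proof}[Proof of Theorem~\ref{thm:riesz}]
Fix $\delta$ by part 1, and then $C_0$ by parts 1 and 2. Take $F_p=1$ for glancing $p$, and an isolating multiplier for every other $p$. In the matrix of Lemma~\ref{lem:criterion}, the rows indexed by glancing points contribute at most $\frac14$ to each row sum and each column sum. The remaining rows contribute at most $\frac14$ by \eqref{eq:A}. The lemma gives the desired bound on the rectangle $Q(2T,2\eps)$. Replace $(T,\eps)$ by $(T/2,\eps/2)$.
\end{proof}

\subsection{Glancing frequencies}

Glancing points are far from all other points of $\Lambda$.

\begin{Lemma}\label{lem:glancing}
For every integer $N\ge1$ there are $\delta\in(0,\frac14]$ and $x_*>0$ with the following property. If $x\ge x_*$, $|n|\ge(1-\delta)x$, $p'\ne p$ and $|n'-n|\le N$, then $|x'-x|\ge\frac14$.
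\end{Lemma}

\begin{proof}
By symmetry we may assume $n>0$, and then $n'>0$ if $x_*$ is large. Write $x=j_{n,k}$ and $x'=j_{n',k'}$. By Lemma~\ref{lem:zeros}, part 2,
\[
|j_{n',k}-x|\le\frac xn\,|n'-n|\le2N .
\]
If $k'=k$, then $|n'-n|\ge\frac12$. The same part of the lemma gives
\[
|x'-x|\ge\frac12\,\frac{n+n'}{x+x'}\ge\frac12\,\frac{\frac32x-N}{2x+2N}\ge\frac14
\]
for large $x_*$. Now suppose that $k'\ne k$ and $|x'-x|<\frac14$. Then $x'$ and $j_{n',k}$ are distinct zeros of $J_{n'}$ in $(0,x+2N]$, at distance at most $2N+1$. The ratio $(n'^2-\frac14)/(x+2N)^2$ is as close to $1$ as we wish when $\delta$ is small and $x_*$ is large. This contradicts Lemma~\ref{lem:zeros}, part 3.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ranges}, part 1]
For glancing $p$ we have $T|x'^2-x^2|\ge C_0|x'-x|$. Therefore
\[
\rho(p'-p)\le\min\Bigl(1,\frac4{C_0^2|x'-x|^2}\Bigr)\min\Bigl(1,\frac4{\eps^2|n'-n|^2}\Bigr).
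\]
Let $N$, $\delta$, $x_*$ be as in Lemma~\ref{lem:glancing}, and let $C_0\ge x_*$. Fix one of the points $p,p'$ and let the other run through its admissible values in one column of $\Lambda$. The Bessel zeros in a column are $3$-separated, so the first factor sums to at most an absolute constant $C$. If $|n'-n|\le N$, it sums to at most $C/C_0^2$, by Lemma~\ref{lem:glancing}. Summing over the columns of $\Lambda$, we obtain the bound
\[
\frac{C(4N+1)}{C_0^2}+\frac{C}{\eps^2N}.
\]
Choose $N$ so that the second term is at most $\frac18$. This determines $\delta$. The first term is at most $\frac18$ for all large $C_0$.
\end{proof}

\subsection{Transversal frequencies}

Near a transversal point, $\Lambda$ is contained in an analytic deformation of a lattice. Let
\[
\phi(X,W)=\sqrt{X^2-W^2}-W\arccos(W/X).
\]
The next lemma is a form of Debye's asymptotics. It is proved in Appendix~\ref{app:debye}.

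\begin{Lemma}\label{lem:debye}
Let $\delta\in(0,1)$. There are $r_0,C>0$ with the following property. For $R\ge C$ and $\beta\in(0,\pi)$ with $|\cos\beta|\le1-\delta$, there is a holomorphic function $\Theta$ on $\{y=(y_0,y_1)\in\CC^2:|y|<r_0\}$, real for real $y$, such that
\begin{equation}\label{eq:debye}
\bigl|\Theta(y)-\phi\bigl(\sqrt{1+y_0},\,\cos\beta+y_1\bigr)\bigr|\le C/R ,
\end{equation}
and $\frac{2R}{\pi}\Theta(y)\in\Z$ whenever $\bigl(R^2(1+y_0),R(\cos\beta+y_1)\bigr)\in\Lambda$.
\end{Lemma}

We split the deformed lattice into curves on which the time frequency varies slowly. A first multiplier removes all the curves except the one through $p$. That curve is uniformly concave, like the dispersion relation of a one-dimensional Schr\"odinger equation, and a second multiplier isolates $p$ on it.

\begin{proof}[Proof of Proposition~\ref{prop:ranges}, part 2]
Put $R=x$ and $\beta=\arccos(n/x)$, and take $\Theta$ from Lemma~\ref{lem:debye}. Describe points $p'$ by coordinates $y$, where $p'-p=(R^2y_0,Ry_1)$. In this proof the constants may depend on $\eps$ and $\delta$, but not on $C_0$. Note that $R>C_0$.

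\emph{Step 1: the curves.} Let $N$ be a large integer. By Dirichlet's theorem there are integers $1\le q\le N$ and $m$ with $|q\beta/\pi-m|\le1/N$. Define
\[
U(y)=\Theta(y)-\Theta(0)+\frac{\pi m}{q}\,y_1,\qquad\Psi=\frac{2q}{\pi}\,U .
\]
Since $2m(n'-n)\in\Z$, Lemma~\ref{lem:debye} gives
\begin{equation}\label{eq:integer}
R\Psi(y)\in\Z\qquad\text{for every }p'\in\Lambda\text{ with }|y|<r_0 .
\end{equation}
We have $\phi_X=\sqrt{X^2-W^2}/X$, $\phi_W=-\arccos(W/X)$ and $\phi_{WW}=(X^2-W^2)^{-1/2}$. Let $|y|\le r_0/2$ and put $\eta=|y|+1/N+1/R$. By \eqref{eq:debye} and Cauchy's estimates, the second derivatives of $U$ are bounded, and
\[
\partial_0U=\tfrac12\sin\beta+O(\eta),\qquad\partial_1U=O(\eta),\qquad\partial_1^2U=\frac1{\sin\beta}+O(\eta).
\]
The constants here depend only on $\delta$. Take $r$ small and $N,R$ large. By the implicit function theorem, the real zeros of $U$ with $|y|<r$ lie on a graph $y_0=H(y_1)$ over $(-r,r)$, and $H'=-\partial_1U/\partial_0U=O(\eta)$. Moreover,
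\begin{equation}\label{eq:concave}
H''=-\frac{\partial_1^2U+2H'\partial_0\partial_1U+H'^2\partial_0^2U}{\partial_0U}=-\frac2{\sin^2\beta}+O(\eta)\le-1 .
\end{equation}
We also have $|\partial_1\Psi(0)|\le2/N+CN/R$. Fix $r$ and $N$ so that, for all large $R$, \eqref{eq:concave} holds and $|\partial_1\Psi(0)|\le\eps/(4\pi)$.

\emph{Step 2: removing the other curves.} Let $\Lambda_p$ be the finite set of points $p'\in\Lambda$ with $|y|<r$ and $\Psi(y)=0$. Apply Lemma~\ref{lem:phase}, with $\eps/2$ in place of $\eps$. By \eqref{eq:integer}, we obtain $F\in\M(C/R,\eps/2)$ with $F(0)=1$, $\|F\|_\infty\le2$ and
\begin{equation}\label{eq:others}
|F(p'-p)|\le e^{-cR},\qquad p'\in\Lambda\setminus\Lambda_p .
\end{equation}

\emph{Step 3: isolating $p$ on its curve.} For $p'\in\Lambda_p$ we have $x'^2-x^2=h(n'-n)$, where $h(s)=R^2H(s/R)$ satisfies $h''\le-1$. The function $h$ has at most two intervals of monotonicity. On a subinterval of length $\ell$ of either one, it varies by at least $\ell^2/2$. Hence $\{|h|\le L\}$ is covered by two intervals of length $2\sqrt L$, and
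\[
\#\{p'\in\Lambda_p:|x'^2-x^2|\le L\}\le10\sqrt L,\qquad L\ge1 .
\]
Lemma~\ref{lem:products}, part 2, gives a function $f$ of type $T/2$, with $f(0)=1$ and $\|f\|_\infty\le e^{C/T}$, that vanishes at $x'^2-x^2$ for all $p'\in\Lambda_p$ with $|x'^2-x^2|\ge1$.

At most ten points of $\Lambda_p\setminus\{p\}$ remain, and each has $|n'-n|\ge\frac12$. A product of factors from Lemma~\ref{lem:products}, part 4, gives a function $g$ of type $\eps/2$, with $g(0)=1$ and $\|g\|_\infty\le C$, that vanishes at the corresponding values $n'-n$.

Define $F_p(p+(\tau,\xi))=F(\tau,\xi)f(\tau)g(\xi)$. Since $R>C_0/T$, it belongs to $\M(T,\eps)$ for large $C_0$. It equals $1$ at $p$, is bounded by $e^{C/T}$, and vanishes on $\Lambda_p\setminus\{p\}$. On the rest of $\Lambda$, \eqref{eq:others} bounds it by $e^{(C-cC_0)/T}$. This is at most $e^{-A/T}$ for large $C_0$.
\end{proof}

\subsection{Low frequencies}

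\begin{proof}[Proof of Proposition~\ref{prop:ranges}, part 3]
Let $X=C_1/T$, with $C_1\ge2C_0$ to be chosen. Lemma~\ref{lem:products} provides three functions, each equal to $1$ at the origin.

First, by part 1 and a dilation, there is $g$ of type $\eps$, with $\|g\|_\infty\le e^{CX}$, that vanishes at all nonzero elements of $\frac12\Z\cap[-2X,2X]$.

Second, in the column of $p$ we have $|x'^2-x^2|\ge|x'-x|^2$, and the numbers $x'$ are $3$-separated. So part 2 applies with $B=1$. It gives $f$ of type $T/2$, with $\|f\|_\infty\le e^{C/T}$, that vanishes at $x'^2-x^2$ for all $p'\ne p$ in this column with $x'\le X$.

Third, part 3 gives $w$ of type $T/2$ with $\|w\|_\infty\le1$ and $|w(\tau)|\le e^{1-cTX^2}$ for $|\tau|\ge\frac34X^2$.

The constants $c,C$ above do not depend on $C_1$. Put $F_p(p+(\tau,\xi))=f(\tau)w(\tau)g(\xi)$. If $p'\ne p$ and $x'\le X$, then $|n'-n|\le2X$, and so $F_p(p')=0$. If $x'>X$, then $x'^2-x^2\ge\frac34X^2$, and so
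\[
|F_p(p')|\le\exp\bigl((CC_1+C+1-cC_1^2)/T\bigr).
\]
For large $C_1$ this is at most $e^{-A/T}$. Finally, $\|F_p\|_\infty\le e^{C(C_1+1)/T}$.
\end{proof}

\section{Flat tori}\label{sec:torus}

On a torus of dimension $d$, the frequencies are $(|m|^2,m)$ with $m$ in a lattice. Seen from the point $(|a|^2,a)$, they become $(2a\cdot m+|m|^2,m)$. The removal of curves in Section~\ref{sec:riesz} now turns into an induction on the rank of the lattice. In this section $D=d$.

\begin{Proposition}\label{prop:torus}
Let $\LL\subseteq\R^d$ be a lattice of any rank, $\eps\in(0,1]$ and $A>0$. There is $C>0$ such that, for all $a\in\R^d$ and $T\in(0,1]$, some $F\in\M(T,\eps)$ satisfies $F(0)=1$, $\|F\|_\infty\le e^{C/T}$ and
\[
|F(2a\cdot m+|m|^2,m)|\le e^{-A/T},\qquad m\in\LL\setminus\{0\}.
\]
\end{Proposition}

\begin{proof}
For rank zero take $F=1$. Otherwise, let $V$ be the span of $\LL$ and let $\LL^*=\{v\in V:v\cdot\LL\subseteq\Z\}$. After an orthogonal projection we may assume $a\in V$.

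Suppose first that $R=|a|>C_0/T$, with $C_0$ large. Apply Minkowski's convex body theorem to a long thin cylinder around $\R a$. It gives $v\in\LL^*\setminus\{0\}$ and $\lambda\in\R$ with
\[
|v-\lambda a/R|\le\eps/(4\pi),\qquad|\lambda|\le C(\LL,\eps).
\]
In particular, $v$ lies in a finite set that does not depend on $a$. Let
\[
\Psi(y_0,y')=(v-\lambda a/R)\cdot y'+\tfrac\lambda2\,(y_0-y'\cdot y').
\]
If $(R^2y_0,Ry')=(2a\cdot m+|m|^2,m)$, then $R\Psi(y)=v\cdot m\in\Z$. So Lemma~\ref{lem:phase}, with $r=1$ and $\eps/2$, gives $F_1\in\M(C/R,\eps/2)$ that is bounded by $e^{-cR}$ at all such points with $v\cdot m\ne0$.

Let $F_2$ be given by the induction hypothesis for $\LL\cap v^\perp$, with parameters $T/2$, $\eps/2$ and $A+1$. Only finitely many sublattices occur, so $\|F_2\|_\infty\le e^{C/T}$ with $C$ independent of $a$ and $C_0$. For large $C_0$, the product $F=F_1F_2$ has the required properties. Fix such a $C_0$.

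Suppose now that $|a|\le C_0/T$, and let $X=C_1/T$ with $C_1\ge4C_0$. Take a basis $(v_i)$ of $\LL^*$. By Lemma~\ref{lem:products}, part 1, there is a product $\prod_ig(v_i\cdot\xi)$ of type $\eps$ in each variable that equals $1$ at $0$, is bounded by $e^{CX}$, and vanishes at all $m\in\LL$ with $0<|m|\le X$. For $|m|>X$ we have $2a\cdot m+|m|^2\ge X^2/2$. Multiply by the function of $\tau$ given by Lemma~\ref{lem:products}, part 3, with $L=X^2/2$. At the points with $|m|>X$ the result is at most $\exp((CC_1+1-cC_1^2)/T)$. Choose $C_1$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Let $\LL$ be the frequency lattice of $\mathbb T$. The set $\{(|m|^2,m):m\in\LL\}$ is separated, so \eqref{eq:M} holds with $M=C/T$. Choose $A$ as in \eqref{eq:A}, and apply Lemma~\ref{lem:criterion} to the translates of the multipliers of Proposition~\ref{prop:torus}. For small $\eps$, a translate of $[-2\eps,2\eps]^d$ embeds in $\omega$. Replace $T$ by $T/4$, and then translate and reverse time.
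\end{proof}

\section{Conclusions}

In a ball, the Schr\"odinger flow keeps the separated modes from cancelling on any open set, at the price of a factor $e^{C/T}$. Observability is therefore decided by single spherical harmonics, that is, by great circles. Three questions are not settled here.
\begin{itemize}
\item Theorem~\ref{thm:main} does not cover sets that miss a great circle while their closures meet them all, such as an open hemisphere for $d\ge3$.
\item We have treated the free equation. It is natural to expect that, as in the disk \cite{ALM}, observability persists after adding a smooth time-independent potential.
\item Inequality \eqref{eq:speed} needs an open observation set, so the method says nothing about sets that are only measurable.
\end{itemize}

\appendix

\section{Proof of Lemma~\ref{lem:debye}}\label{app:debye}

We follow Debye's saddle point argument \cite[Chapter~VIII]{Watson}, keeping track of uniformity in the complex parameters. Put $X=\sqrt{1+y_0}$ and $W=\cos\beta+y_1$. The Hankel function has the representation \cite[\S6.21]{Watson}
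\[
H^{(1)}_{RW}(RX)=\frac1{\pi i}\int_{-\infty}^{\infty+\pi i}e^{R(X\sinh w-Ww)}\,dw,\qquad\operatorname{Re}X>0 .
\]
The function $X\sinh w-Ww$ has the critical point $w_c=i\arccos(W/X)$. At $w=w_c+z$ it equals $i\phi(X,W)+S_y(z)$, where
\[
S_y(z)=i\sqrt{X^2-W^2}\,(\cosh z-1)+W(\sinh z-z).
\]
Define a smooth path $z(a)=a+i(b(a)-\beta)$, $a\in\R$, by
\[
b(a)=\arccos\Bigl(\frac{a}{\sinh a}\cos\beta-\delta\tanh a\Bigr)\in(0,\pi).
\]
It has bounded derivative and $z(0)=0$. Furthermore,
\[
\operatorname{Re}S_0(z(a))=\sinh a\cos b(a)-a\cos\beta=-\delta\sinh a\tanh a .
\]
On this path $|\cosh z-1|+|\sinh z-z|\le C\sinh a\tanh a$. So, if $r_0$ is small,
\[
\operatorname{Re}S_y(z(a))\le-\tfrac\delta2\sinh a\tanh a\le-ca^2,\qquad|y|<r_0 .
\]
We have $\cos b(a)\to\mp\delta$ as $a\to\pm\infty$. Thus, for small $r_0$, the integrand decays doubly exponentially between the ends of the original contour and those of the path $w_c+z(a)$. We may therefore integrate along the latter. Substituting $a=\sigma/\sqrt R$ and using the Gaussian bound above, we find
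\[
\sqrt R\,e^{-iR\phi(X,W)}H^{(1)}_{RW}(RX)\longrightarrow\frac{z'(0)}{\pi i}\int_\R\exp\Bigl(\tfrac i2\sqrt{X^2-W^2}\,z'(0)^2\sigma^2\Bigr)d\sigma
\]
as $R\to\infty$, uniformly in $\beta$ and $y$. The limit is a convergent Gaussian integral. It is continuous in $(\beta,y)$ and never zero. After reducing $r_0$, for large $R$ we can write
\[
\sqrt R\,H^{(1)}_{RW}(RX)=\exp\bigl(iR\phi(X,W)+\ell(y)\bigr),
\]
with $\ell$ holomorphic and uniformly bounded. Set
\[
\Theta(y)=\phi(X,W)+\frac{\ell(y)-\overline{\ell(\bar y)}}{2iR}.
\]
This function is holomorphic and satisfies \eqref{eq:debye}. For real $y$, the number $R\Theta(y)$ is an argument of $H^{(1)}_{RW}(RX)$.

Finally, let $(x^2,n)\in\Lambda$. The real part of $H^{(1)}_{|n|}(x)$ is $J_{|n|}(x)=0$. Also $H^{(1)}_{-|n|}=e^{i\pi|n|}H^{(1)}_{|n|}$ and $2n\in\Z$. Hence every argument of $H^{(1)}_n(x)$ lies in $\frac\pi2\Z$. \qed

\section{Riesz sequences and multipliers}\label{app:mult}

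\subsection{A criterion for the lower Riesz bound}

We work in $\R\times\R^D$ and write $\sinc x=(\sin x)/x$.

\begin{Definition}\label{def:M}
Let $Q(T,\eps)=[-T,T]\times[-\eps,\eps]^D$. The class $\M(T,\eps)$ consists of the functions $F(\zeta)=\int e^{i\zeta\cdot z}d\mu(z)$, where $\mu$ is a finite complex measure supported in $Q(T,\eps)$. A function of one variable has \emph{type} $T$ if it has this form with $\mu$ supported in $[-T,T]$. The norm $\|F\|_\infty$ is the supremum over real arguments. The \emph{window} is
\[
\rho(\tau,\xi)=\sinc^2(T\tau/2)\prod_{i=1}^D\sinc^2(\eps\xi_i/2).
\]
\end{Definition}

These classes are invariant under translations, and types add under multiplication. The window is even, belongs to $\M(T,\eps)$, and has integral $(2\pi)^{1+D}/(T\eps^D)$. If $\Lambda$ is a separated set and $T\le1$, then
\begin{equation}\label{eq:M}
\sum_{p\in\Lambda}\rho(\zeta-p)\le M,\qquad\zeta\in\R^{1+D},
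\end{equation}
holds with $M=C/T$, where $C$ depends on $\eps$, $D$ and the separation.

The following lemma is a quantitative form of a known principle: bounds on individual coefficients give a Riesz bound on a slightly larger set \cite{Kahane,OU}.

\begin{Lemma}\label{lem:criterion}
Let $\Lambda\subseteq\R^{1+D}$ satisfy \eqref{eq:M}. For $p\in\Lambda$, let $F_p\in\M(T,\eps)$ satisfy $F_p(p)=1$ and $\|F_p\|_\infty\le K$. Suppose that the matrix $|F_p(p')|\rho(p'-p)$, $p\ne p'$, has row sums and column sums at most $\frac12$. Then every finite sum $G(z)=\sum_pa_pe^{ip\cdot z}$ satisfies
\[
\sum_p|a_p|^2\le\frac{4K^2M}{T\eps^D}\int_{Q(2T,2\eps)}|G|^2 .
\]
\end{Lemma}

\begin{proof}
We have $F_p(\zeta)\rho(\zeta-p)=\int e^{i\zeta\cdot z}h_p(z)\,dz$, with $h_p\in L^2$ supported in $Q=Q(2T,2\eps)$. Put
\[
b_p=\int_QGh_p=\sum_{p'}a_{p'}F_p(p')\rho(p'-p).
\]
Schur's test gives $\|b-a\|_{\ell^2}\le\frac12\|a\|_{\ell^2}$, and so $\|a\|_{\ell^2}\le2\|b\|_{\ell^2}$.

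Write $1_QG=\int e^{i\zeta\cdot z}\gamma(\zeta)\,d\zeta$ in the $L^2$ sense, so that $\|\gamma\|_{L^2}^2=(2\pi)^{-1-D}\int_Q|G|^2$. Then $b_p=\int\gamma F_p\,\rho(\cdot-p)$. By the Cauchy--Schwarz inequality,
\[
|b_p|^2\le K^2\Bigl(\int\rho\Bigr)\int|\gamma(\zeta)|^2\rho(\zeta-p)\,d\zeta .
\]
Sum over $p$ and use \eqref{eq:M}.
\end{proof}

\subsection{Multipliers in one variable}

Estimates of the kind in part 2 below are standard in the study of fast controls \cite{Miller,Seidman}.

\begin{Lemma}\label{lem:products}
Let $T,\eps\in(0,1]$. In each case there is a function with the stated properties that equals $1$ at the origin.
\begin{enumerate}
\item For an integer $N\ge1$: it has type $\eps$, is bounded by $(4e/\eps)^{2N}$, and vanishes at the integers $0<|m|\le N$.
\item For a finite set $\mathcal T\subseteq\R\setminus(-1,1)$ with $\#(\mathcal T\cap[-L,L])\le B\sqrt L$ for all $L\ge1$: it has type $T$, is bounded by $e^{C/T}$ with $C=C(B)$, and vanishes on $\mathcal T$.
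\item For $L>0$: it has type $T$, is bounded by $1$, and is bounded by $e^{1-TL/e}$ outside $(-L,L)$.
\item For a real number $m$ with $|m|\ge\frac12$: it has type $\eps$, is bounded by $4/\eps$, and vanishes at $m$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $h>0$ and $0<h|\lambda|\le1$, let $s_{h,\lambda}(x)=\sin(h(\lambda-x))/\sin(h\lambda)$. This function has type $h$, equals $1$ at $0$, vanishes at $\lambda$, and is bounded by $2/(h|\lambda|)$.

1. Take $\prod_{0<|m|\le N}s_{h,m}$ with $h=\eps/(2N)$, and use $N!\ge(N/e)^N$.

2. List $\mathcal T$ as $\lambda_1,\lambda_2,\dots$ by increasing modulus, so that $|\lambda_i|\ge i^2/B^2$. Let $N=\lceil\pi B^2/T\rceil$ and $h=B^2/N^2$. Form the product over $i$ of the following factors: $\cos(\pi x/(2\lambda_i))$ if $h|\lambda_i|\ge1$, and $s_{h,\lambda_i}(x)$ otherwise. The second case occurs only for $i\le N$. The type of the product is at most
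\[
N\,\frac{\pi B^2}{2N^2}+\sum_{i>N}\frac{\pi B^2}{2i^2}\le\frac{\pi B^2}N\le T .
\]
The product is bounded by $\prod_{i\le N}(2N^2/i^2)\le(2e^2)^N$.

3. Take $\sinc^N(ex/L)$ with $N=\lfloor TL/e\rfloor$.

4. Take $s_{h,m}$ with $h=\min(\eps,1/|m|)$.
\end{proof}

\subsection{Multipliers with an analytic phase}

The last lemma selects one level set of an analytic function. Its error is exponentially small, which allows it to be combined with the exponentially large factors of Lemma~\ref{lem:products}.

\begin{Lemma}\label{lem:phase}
Given $r,B,\eps>0$ and $D$, there are $c,C>0$ with the following property. Let $\Psi$ be holomorphic and bounded by $B$ on $\{y=(y_0,y')\in\CC^{1+D}:|y|<r\}$, and real for real $y$. Assume that
\[
\Psi(0)=0,\qquad|\partial_i\Psi(0)|\le\frac{\eps}{2\pi},\quad i=1,\dots,D .
\]
Then, for every $R\ge C$, there is $F\in\M(C/R,\eps)$ with $F(0)=1$ and $\|F\|_\infty\le2$ such that
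\[
|F(R^2y_0,Ry')|\le e^{-cR}
\]
for all real $y$ with $|y|\ge r$, and for all real $y$ with $|y|<r$ and $R\Psi(y)\in\Z\setminus\{0\}$.
\end{Lemma}

\begin{proof}
By Cauchy's estimates there is $r_1\le\frac12\min(r,\eps)$, depending only on $r,B,\eps,D$, such that $\pi|\nabla\Psi(y)-\nabla\Psi(0)|\le\eps/8$ for complex $|y|\le r_1$. Fix a smooth function $0\le\chi\le1$ on $\R^{1+D}$, supported in $|y|<r_1$ and equal to $1$ for $|y|\le r_1/2$. Let
\[
G(y)=\chi(y)\,e^{-Ry\cdot y}\sinc(\pi R\Psi(y))=\int_{-1/2}^{1/2}\chi(y)\,e^{R(-y\cdot y+2\pi i\sigma\Psi(y))}\,d\sigma .
\]
Then $G(0)=1$, $|G|\le1$, and $G$ vanishes at the points $y$ listed in the statement. By Fourier inversion,
\[
G(y)=\int k(z)e^{iRy\cdot z}dz,\qquad k(z)=\Bigl(\frac R{2\pi}\Bigr)^{1+D}\int G(y)e^{-iRy\cdot z}dy .
\]
We claim that $k$ is exponentially small outside $Z=Q(L,\eps)$, where $L=\pi B/r+\eps$.

Let $z\notin Z$ and $|\sigma|\le\frac12$. The vector $\zeta=z-2\pi\sigma\nabla\Psi(0)$ has length at least $\eps/2$. Fix a smooth function $0\le\psi\le r_1/4$, supported in $|y|<r_1/2$ and equal to $r_1/4$ for $|y|\le r_1/4$. In the integral over $y$, move the contour to $\tilde y=y-i\psi(y)\zeta/|\zeta|$. This is Cauchy's theorem on the lines parallel to $\zeta$, because $\chi=1$ on the support of $\psi$. Since $\Psi$ is real at real points,
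\[
\operatorname{Re}\bigl(-\tilde y\cdot\tilde y+2\pi i\sigma\Psi(\tilde y)-i\tilde y\cdot z\bigr)
\le-|y|^2+\psi^2-\psi|\zeta|+\frac\eps8\psi\le-|y|^2-\frac\eps4\psi\le-c .
\]
Thus $|k(z)|\le CR^{1+D}e^{-cR}$ outside $Z$.

Derivatives of $G$ of order $m$ are $O(R^m)$. So integration by parts gives also $|k(z)|\le CR^{1+D}|z|^{-2D-4}$. The geometric mean of the two bounds is integrable outside $Z$. With a smaller $c$, we obtain
\[
\int_{\R^{1+D}\setminus Z}|k|\le Ce^{-cR}.
\]
The function
\[
\tilde F(\tau,\xi)=\int_Zk(z)\,e^{i(\tau z_0/R+\xi\cdot z')}\,dz
\]
belongs to $\M(L/R,\eps)$, and $|\tilde F(R^2y_0,Ry')-G(y)|\le Ce^{-cR}$ for all real $y$. For large $R$, take $F=\tilde F/\tilde F(0)$ and reduce $c$ once more.
\end{proof}

\end{document}
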